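# Universality of the rightmost eigenvalue of elliptic random matrices, from Tracy–Widom to Gumbel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rightmost eigenvalues of a real or complex elliptic random matrix have the same asymptotic statistics as in the Gaussian ensemble. The result is uniform in the correlation parameter $\tau\in[0,1]$ and requires only $4+\kappa$ moments. In particular, Bender's transition from the Tracy–Widom law to the Gumbel law, which Bothner and Little expressed through an integro-differential Painlevé II function, is universal. The same argument proves the Gumbel law for the spectral radius and the rightmost eigenvalue of real matrices with independent entries, including random sign matrices.

## 1. Introduction

Fix $\kappa\in(0,1]$ and a large constant $C_0$. Let $\mathbb F\in\{\mathbb R,\mathbb C\}$ and $\tau=\tau_n\in[0,1]$. A random matrix $X\in\mathbb F^{n\times n}$ is *elliptic with parameter $\tau$* if:

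- the pairs $(x_{ij},x_{ji})$, $i<j$, and the diagonal entries are independent and centred;
- $\mathbb E|\sqrt n\,x_{ij}|^{4+\kappa}\le C_0$ for all $i,j$;
- for $i\ne j$, $\mathbb E|x_{ij}|^2=1/n$ and $\mathbb E\,x_{ij}x_{ji}=\tau/n$, and if $\mathbb F=\mathbb C$ also $\mathbb E\,x_{ij}^2=\mathbb E\,x_{ij}\bar x_{ji}=0$.

The entries need not be identically distributed or have a density. The Gaussian example is the elliptic Ginibre ensemble
$$X^{\rm G}=\sqrt\tau\,H+\sqrt{(1-\tau)/n}\;Z .$$
Here $H$ is a GOE or GUE matrix with limiting spectrum $[-2,2]$, and $Z$ is an independent matrix of standard $\mathbb F$-Gaussians. Its eigenvalues fill the ellipse $\mathcal E_0$ with semi-axes $1\pm\tau$.

Write $\lambda_j$ for the eigenvalues of $X$, $\mu_X=\sum_j\delta_{\lambda_j}$, and $\Lambda(X)=\max_j\operatorname{Re}\lambda_j$. The quantity $\Lambda$ decides the stability of a linear system with coefficient matrix $X-cI$.

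### Previous results

For the complex Gaussian ensemble, Bender [Be] found the limit law of $\Lambda$ in all regimes of
$$\sigma_n=n^{1/6}\sqrt{1-\tau_n}.$$
It is Tracy–Widom if $\sigma_n\to0$, Gumbel if $\sigma_n\to\infty$, and an interpolating law $F_\sigma$ if $\sigma_n\to\sigma\in(0,\infty)$. He conjectured that the transition is universal. Bothner and Little [BL] proved that
$$F_\sigma(t)=\exp\Big[-\int_t^\infty(s-t)\int p(s,y)^2\,d\nu_\sigma(y)\,ds\Big],\qquad \partial_t^2p=\Big(t+y+2\int p^2d\nu_\sigma\Big)p,$$
where $\nu_\sigma=\mathcal N(0,\sigma^2/2)$ and $p\sim\operatorname{Ai}(t+y)$ as $t\to\infty$. The real Gaussian edge kernels were found by Akemann and Phillips [AP].

For non-Gaussian entries, edge universality was, to my knowledge, known only at the two endpoints.

- For $\tau=1$ it is the edge universality of Wigner matrices [So, EYY, LY].
- For $\tau=0$, local statistics near a boundary point are universal [CES]. For *complex* i.i.d. entries with all moments finite, $\Lambda$ was located in [CESX2]. In the same setting, Cipolloni, Erdős and Xu [CEX] proved Gumbel and Poisson limits for the extremal eigenvalues, settling a conjecture of Bordenave and Chafaï on the spectral radius. They left the real case open.

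For $0<\tau<1$ there are bulk results: the local law [AK], and universality at weak non-Hermiticity for smooth entry distributions [Os].

### New results

The eigenvalue spacing at the right edge is
$$\ell=\sqrt{d/n},\qquad\text{where } d=\max(1-\tau,\,n^{-1/3}).$$

**Theorem 1.** Fix $\tau_0<1$. There is $\epsilon=\epsilon(\kappa)>0$ such that the following holds for $n\ge n_0(\kappa,C_0,\tau_0)$. Let $X,X'$ be elliptic with the same $\mathbb F$ and $\tau$. Suppose that one of the following holds:

- **(A)** $\tau\in[0,1]$ is arbitrary and $\mathcal D=\{\operatorname{Re}z\ge1+\tau-n^\epsilon\ell\}$;
- **(B)** $\tau\le\tau_0$ and $\mathcal D$ is a disc of radius $n^\epsilon\ell$ centred on $\partial\mathcal E_0$;
- **(C)** $\tau=0$ and $\mathcal D=\{|z|\ge1+\sqrt{\log n/(6n)}\}$.

Let $f,g:\mathbb C\to[0,\infty]$ be Borel functions with $f=0$ off $\mathcal D$ and
$$g(z)\ge f(w)+n^{-\epsilon}\quad\text{whenever } f(w)>0\text{ and }|z-w|\le n^{-\epsilon}\ell.$$
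Then
$$\mathbb E\,e^{-\mu_X(g)}\le\mathbb E\,e^{-\mu_{X'}(f)}+n^{-\epsilon}.$$

Take $f$ and $g$ equal to $\infty$ on two half-planes and zero elsewhere. For both fields, all $\tau\in[0,1]$ and all $x\ge1+\tau-n^\epsilon\ell$, this gives
$$\mathbb P\big(\Lambda(X)\le x-n^{-\epsilon}\ell\big)\le\mathbb P\big(\Lambda(X')\le x\big)+n^{-\epsilon}.\tag{1}$$
The roles of $X$ and $X'$ can be exchanged. Case (C) gives the same inequality for the spectral radius.

Point process limits transfer too. Rescale the two coordinates by lengths at least $\ell/\log n$, in such a way that every compact set eventually corresponds to a subset of $\mathcal D$. Let $\phi,\chi\ge0$ be continuous and compactly supported, with $\chi=1$ near $\operatorname{supp}\phi$. Apply the theorem in the rescaled coordinates to $(f,g)=(\phi,\phi+\theta\chi)$ and to $((\phi-\theta)_+,\phi)$, and let $\theta\downarrow0$. If the Gaussian process converges, the Laplace functionals for $X$ converge to the same limit.

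Together with the Gaussian limits in [Be], this proves the following.

**Corollary 2 (universality of the transition).** Let $X$ be complex elliptic with $\tau_n\in[0,1)$.

(a) If $\sigma_n\to\sigma<\infty$, then
$$\mathbb P\big(n^{2/3}(\Lambda(X)-1-\tau_n)\le t\big)\to F_\sigma(t),$$
where $F_0$ is the Tracy–Widom law. If $\sigma>0$, the points $n^{2/3}(\operatorname{Re}\lambda_j-1-\tau_n,\ \operatorname{Im}\lambda_j/\sigma_n)$ converge to Bender's interpolating Airy process.

(b) If $\sigma_n\to\infty$, put $\hat\tau=(1+\tau_n)/2$, $L=6\log\sigma_n$, and
$$a_n=\ell\sqrt{\hat\tau/L},\qquad b_n=\frac{\ell\,\sigma_n^{3/2}}{(\hat\tau L)^{1/4}},\qquad x_n=1+\tau_n+a_n\Big(\frac L2-\frac54\log L-\log(2\pi\hat\tau^{3/4})\Big).$$
Then $\mathbb P(\Lambda(X)\le x_n+a_nt)\to e^{-e^{-t}}$. The points $((\operatorname{Re}\lambda_j-x_n)/a_n,\ \operatorname{Im}\lambda_j/b_n)$ converge to the Poisson process with intensity $\pi^{-1/2}e^{-x-y^2}$.

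The Gaussian limits in [Ri, RS, CESX1] give the next corollary.

**Corollary 3 (independent entries, real or complex).** Let $X$ be elliptic with $\tau=0$. Put $\iota=\frac12$ if $\mathbb F=\mathbb R$ and $\iota=1$ if $\mathbb F=\mathbb C$. Then
$$\mathbb P\Big(\max_j|\lambda_j|\le1+\sqrt{\frac{\gamma_n}{4n}}+\frac t{\sqrt{4n\gamma_n}}\Big)\to e^{-\iota e^{-t}},\qquad\gamma_n=\log\frac n{2\pi(\log n)^2}.$$
The same limit holds for $\Lambda(X)$ with $\gamma_n=\frac12\big(\log n-5\log\log n-\log(2\pi^4)\big)$.

For real matrices with $0<\tau<1$, Theorem 1 reduces the problem to the Gaussian ensemble, whose limits we do not recompute. Case (B) gives local universality at every boundary point of the ellipse. The theorem would fail at $\tau=1$ if $4+\kappa$ were replaced by an exponent below $4$ [LY].

### Method

We use Girko's Hermitization and Lindeberg replacement, but need no a priori local law or least singular value bound for the non-Gaussian matrix. All the required estimates are encoded in a penalty $S_0\ge0$ whose derivatives are controlled by its own value. As a result, $e^{-S_0}$ has small derivatives on average, at every matrix. It then suffices to show that $S_0$ is small for $X^{\rm G}$. A deterministic lemma converts smallness of $S_0$ into eigenvalue counts.

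Self-bounding observables appear in [LLM], and smooth singular value cutoffs in [CEX].

### Conventions and the Gaussian input

Put
$$a=10^{-3},\quad\rho=n^{-a\kappa/20},\quad r=n^{-a/10}\ell,\quad s_*=n^{-1+a},\quad\eta_*=n^{-3/4}d^{-1/4}.$$
We take $\epsilon$ to be a sufficiently small absolute multiple of $\kappa$. The notation $A\prec B$ means $|A|\le n^{C\epsilon}B$ for large $n$, with $C$ absolute. Other constants $c,C$ may depend on $\kappa,C_0,\tau_0$, but never on $n$ or $\tau$. "W.o.p." means with probability $1-O(n^{-D})$ for every $D$.

Let $s_i(z)$ be the singular values of $X-z$, let $s(z)$ be the smallest one, and put
$$N(z,\eta)=\sum_i\frac{\eta^2}{s_i(z)^2+\eta^2}.$$
Let $\mathcal D^+$ be the $\ell$-neighbourhood of $\mathcal D$.

**Proposition 4.** The following hold for $X^{\rm G}$ in each of the cases (A), (B), (C).

(i) W.o.p., for all $z\in\mathcal D^+$, we have $N(z,\eta)\le n^{7\epsilon}$ for $\eta\le\eta_*$, and $N(z,\eta)\le Cn\eta$ for $\eta\ge\eta_*$.

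(ii) $\mathbb E\operatorname{area}\{z\in\mathcal D^+:s(z)\le s_*\}\le n^{-a}\ell^2$.

Sections 2–4 deduce Theorem 1 from this proposition. Sections 5–7 prove it.

## 2. A replacement lemma

For $e=\{i,j\}$, possibly with $i=j$, let $x_e$ be the vector of real coordinates of $(x_{ij},x_{ji})$. Write $\partial^m$ for any partial derivative of order $m$ in the matrix entries, and $\partial_e^m$ for one involving only $x_e$. For a smooth function $\Phi$, put
$$\mathcal M_e(Y)=\sup_Q\max_{1\le m\le4}|\partial_e^m\Phi(Y+Q)|,$$
where $Q$ is supported on $e$ and has Euclidean norm at most $2n^{-\kappa/20}$.

**Lemma 5.** Let $\Phi:\mathbb F^{n\times n}\to[0,1]$ satisfy $\Phi(DYD)=\Phi(Y)$ for all diagonal sign matrices $D$. Suppose $|\partial^m\Phi|\le M_1$ for $m\le9$, and that for every $Y$,
$$n^{-2}\sum_{i<j}\mathcal M_{ij}(Y)+n^{-1}\sum_i\mathcal M_{ii}(Y)\le M_2.$$
Then $|\mathbb E\Phi(X)-\mathbb E\Phi(X')|\le C(M_2+n^{-1/2}M_1+n^{-\kappa/4})$.

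*Proof.* For $0\le k\le4$,
$$\mathbb E|x_e|^k\mathbf 1\{|x_e|>n^{-\kappa/20}\}\le Cn^{-2-\kappa/4}.$$
At a cost $Cn^{-\kappa/4}$, set all such large $x_e$ and $x'_e$ to zero. The matrices are then *admissible*: the $x_e$ are independent, $|\mathbb Ex_e|\le Cn^{-2}$, and $\mathbb E|x_e|^4\le Cn^{-2}$. Their off-diagonal second moments agree up to $O(n^{-2})$.

As in [KY], let $X^t$ use $x_e$ with probability $t$ and $x_e'$ otherwise, independently over $e$. Let $X^{t,e}$ be $X^t$ with its $e$-entries set to zero. Then
$$\frac d{dt}\mathbb E\Phi(X^t)=\sum_e\mathbb E\big[\Phi(X^{t,e}+x_e)-\Phi(X^{t,e}+x'_e)\big].$$
Use Taylor's formula, with a second-order remainder on the diagonal and a fourth-order remainder off it. Apart from the third-order terms, a diagonal $e$ contributes at most $Cn^{-1}\mathbb E\mathcal M_e(X^t)$ and an off-diagonal $e$ at most $Cn^{-2}\mathbb E\mathcal M_e(X^t)$. These contributions sum to at most $CM_2$.

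There are $O(n^2)$ third-order terms, with coefficients $O(n^{-3/2})$. It therefore suffices to show, for admissible $Y$ and $i\neq j$, that
$$|\mathbb E\,\partial_{ij}^3\Phi(Y)|\le CM_1/n.\tag{2}$$
The following argument is a form of the unmatched-index principle (see [CESX2]).

Let $D_j$ flip the $j$th coordinate. Call $\Psi$ *$j$-odd* if $\Psi(D_jYD_j)=-\Psi(Y)$. In that case
$$2\mathbb E\Psi(Y)=\mathbb E\Psi(Y)-\mathbb E\Psi(D_jYD_j).$$
Flip the pairs $y_{\{j,k\}}$, $k\ne j$, one at a time. Step $k$ contributes $\mathbb E[\Psi(Y^k+y_{\{j,k\}})-\Psi(Y^k-y_{\{j,k\}})]$, where $Y^k$ is admissible and independent of $y_{\{j,k\}}$. The even Taylor terms cancel. Expanding to two different orders gives
$$|\mathbb E\Psi(Y)|\le Cn^{-1/2}\|\Psi\|_{C^3},\tag{3}$$
$$|\mathbb E\Psi(Y)|\le Cn^{-1}\|\Psi\|_{C^4}+Cn^{-3/2}\sum_{k\ne j}\max|\mathbb E\,\partial^3_{jk}\Psi(Y^k)|.\tag{4}$$

The function $\Psi=\partial^3_{ij}\Phi$ is $j$-odd, so (4) applies. For $k\notin\{i,j\}$, the function $\partial^3_{jk}\Psi$ is $k$-odd, so (3) bounds its expectation by $Cn^{-1/2}M_1$. The single term $k=i$ is at most $M_1$. This proves (2). ∎

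## 3. Counting eigenvalues when the pseudospectrum is thin

In Sections 3 and 4, fix $\eta=n^{-1+a/2}$. Choose a smooth partition of unity $\psi_\zeta(z)=\psi((z-\zeta)/r)\ge0$, indexed by $\zeta\in r\mathbb Z^2$, with $\psi_\zeta$ supported in the disc $D(\zeta,r)$. Put $B_\zeta=D(\zeta,3r)$ and
$$\mathcal L_\eta(z)=\sum_i\log(s_i(z)^2+\eta^2),\qquad L_\zeta=\frac1{4\pi}\int\Delta\psi_\zeta\,\mathcal L_\eta,\qquad W_\zeta=\frac1{r^2}\int_{B_\zeta}N(z,\eta)\,d^2z.$$
We have $\Delta\mathcal L_0=4\pi\mu_X$. With $Y=X-z$,
$$\Delta\mathcal L_\eta=4\eta^2\operatorname{Tr}(YY^*+\eta^2)^{-1}(Y^*Y+\eta^2)^{-1}\in[0,4n/\eta^2].$$
So $\mathcal L_\eta$ is subharmonic and $0\le L_\zeta\le n^3$.

**Lemma 6.** If $\|X\|\le n$, $|\zeta|\le2n$ and $W_\zeta\le\rho^{1/2}$, then
$$|L_\zeta-\mu_X(\psi_\zeta)|\le C\rho^{1/4}\big(1+\mu_X(B_\zeta)\big).$$

*Proof.* Put $U=\mathcal L_\eta-\mathcal L_0\ge0$. Fix $k_0$ with $\rho^{k_0/4}\le n^{-3}$. Let $r'=2r/k_0$ and
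$$I_k=r^{-2}\int_{D(\zeta,r+kr')}U.$$
The quantity to be bounded is at most $CI_0$. Local integrability of the logarithm gives $I_{k_0}\le Cn\log n$.

The set $E=\{z\in B_\zeta:s(z)\le\eta\}$ has area at most $2\rho^{1/2}r^2$. Off $E$ we have $U\le2N(z,\eta)$. On $E$ we use subharmonicity of $\mathcal L_\eta$, which gives
$$U(z)\le\frac1{\pi r'^2}\int_{D(z,r')}U+2\sum_j\log_+\frac{r'}{|z-\lambda_j|}.$$
By Cauchy–Schwarz, each logarithm has integral at most $C\rho^{1/4}r^2$ over $E$. Hence, for $k<k_0$,
$$I_k\le C\rho^{1/2}I_{k+1}+C\rho^{1/4}\big(1+\mu_X(B_\zeta)\big).$$
Iterating $k_0$ times proves the lemma. ∎

Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put
$$p=\lceil20/\epsilon\rceil,\qquad h(L)=L\,\chi(L/\rho^{1/5})^{2p}.$$
Under the hypotheses of Lemma 6,
$$|h(L_\zeta)-\mu_X(\psi_\zeta)|\le3\rho^{1/5}\mu_X(B_\zeta).\tag{5}$$
Indeed, $|h(L)-L|\le2\rho^{1/5}$ for $L\geq 0$, and both sides of (5) vanish if $B_\zeta$ contains no eigenvalue. Thus the many empty discs contribute no error.

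## 4. Proof of Theorem 1

### 4.1 The observable

Let
$$G(z)=\begin{pmatrix}-i\eta&X-z\\(X-z)^*&-i\eta\end{pmatrix}^{-1}.$$
View it as an $n\times n$ array of $2\times2$ blocks $G_{kl}$, grouping the indices $k$ and $n+k$. For a square matrix, $\Re$ and $\Im$ denote its Hermitian real and imaginary parts.

Let $\mathcal Z$ be the set of $\zeta\in r\mathbb Z^2$ with $|\zeta|\le2n$ and $\operatorname{dist}(\zeta,\mathcal D)\le\ell/2$. For $\zeta\in\mathcal Z$, let $z$ range over an $n^{-3}$-net of $B_\zeta$.

The *control variables with label $\{k,l\}$* are the real and imaginary parts of the entries of
$$\rho^{-1}\big(G_{kl}(z)-\delta_{kl}\Re G_{kk}(\zeta)\big)\qquad\text{and, if $k=l$, of}\qquad n^{-\epsilon}G_{kk}(\zeta).$$
Given numbers $f_\zeta\in[0,2n^\epsilon]$, define
$$S_0=\sum_{u\ \rm control}u^{2p}+\sum_{\zeta\in\mathcal Z}(W_\zeta/\rho^{1/2})^{2p},\qquad S_f=\sum_{\zeta\in\mathcal Z}f_\zeta\,h(L_\zeta).$$
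These sums have fewer than $n^{15}$ terms. Put $S=S_0+S_f$ and $\Phi=e^{-S}$.

**Lemma 7.** $\mathbb E\Phi(X)-\mathbb E\Phi(X')\prec\rho^{1/2}$.

*Proof.* We check the hypotheses of Lemma 5. Conjugation by a sign matrix multiplies each control variable by $\pm1$ and fixes $W_\zeta$ and $L_\zeta$. So $\Phi$ is invariant.

Since $\|G\|\le n$, the derivatives of $S$ of order at most 9 are bounded by a fixed power of $n$. Where $S>n^\epsilon$, the derivatives of $\Phi$ are therefore $O(n^{-10})$.

Now consider a matrix with $S\le n^\epsilon$. All control variables are at most $n^\epsilon$ in absolute value, and $G$ is $\eta^{-2}$-Lipschitz in $z$. Hence
$$\|G_{kl}(z)-\delta_{kl}\Re G_{kk}(\zeta)\|\prec\rho,\qquad\|G_{kk}(z)\|\prec1\qquad(z\in B_\zeta).\tag{6}$$
A derivative of $G$ is a sum of products $\pm GVG\cdots VG$, where each $V$ is bounded and supported on the blocks of one pair. This gives the following bounds for $1\le m\le9$.

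*Control variables.* We always have $\partial^mu\prec\rho^{-1}$. If the label of $u$ is disjoint from $e$, then $\partial^m_eu\prec\rho$, because the first and last factors are off-diagonal blocks.

*The variables $W_\zeta$.* We have $N=\frac\eta2\operatorname{Im}\operatorname{Tr}G$. Each term of $\partial^m\operatorname{Tr}G$ contains one block of $G^2$, and its other factors are blocks of $G$ and $V$. Since $GG^*=G^*G=\Im G/\eta$, (6) gives $\eta\|(G^2)_{kl}\|\prec\rho$. So $\partial^mW_\zeta\prec\rho$.

*The variables $L_\zeta$.* Since $\mathcal L_\eta=-\log|\det G|$, the derivative $\partial^m\mathcal L_\eta$ is the real part of a polynomial in boundedly many entries of $G$. By (6), it is constant on $B_\zeta$ up to an error $\prec\rho$. As $\int\Delta\psi_\zeta=0$ and $\int|\Delta\psi_\zeta|\le C$, we get $\partial^mL_\zeta\prec\rho$.

Next we use the self-bounding inequalities
$$|u|^{2p-m}\le n^{9\epsilon}u^{2p}+n^{-30},\qquad|h^{(m)}|\le C\rho^{-m/5}(n^{9\epsilon}h+n^{-30}).$$
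They follow by distinguishing whether $|u|$, respectively $\chi$, exceeds $n^{-\epsilon}$. With the chain rule they give $\partial^mS\prec\rho^{-m}$. So we may take $M_1\prec\rho^{-9}$.

Let $S^{(i)}$ be the sum of $u^{2p}$ over control variables whose label contains $i$. For $e=\{i,j\}$ and $1\le m\le4$, the same bounds give $\partial_e^mS\prec\rho^{1/2}+\rho^{-4}(S^{(i)}+S^{(j)})$. Therefore
$$\partial_e^m\Phi\prec\rho^{1/2}+\rho^{-16}(S^{(i)}+S^{(j)}).\tag{7}$$

It remains to handle the supremum in $\mathcal M_e(Y)$. Suppose $S(Y+Q)\le n^\epsilon$. Expand the resolvent of $Y$ around that of $Y+Q$ and use (6). Every control variable satisfies $u(Y)-u(Y+Q)\prec n^{-\kappa/20}/\rho$, so this difference is at most $n^{-\epsilon}$. Consequently
$$S^{(i)}(Y+Q)\le CS^{(i)}(Y)+n^{-10},\qquad\sum_kS^{(k)}(Y)\le Cn^\epsilon.$$
So, for every $Y$, (7) yields
$$\mathcal M_{ij}(Y)\prec\rho^{1/2}+\rho^{-16}\big(S^{(i)}(Y)+S^{(j)}(Y)\big)\,\mathbf 1\Big\{\sum_kS^{(k)}(Y)\le Cn^\epsilon\Big\}.$$
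Averaging gives $M_2\prec\rho^{1/2}+\rho^{-16}/n$, and Lemma 5 applies. ∎

### 4.2 The penalty is small

**Lemma 8.** Every elliptic $X$ satisfies $\mathbb E(1-e^{-S_0(X)})\prec\rho^{1/2}$.

*Proof.* By Lemma 7 with all $f_\zeta=0$, it suffices to treat $X^{\rm G}$. We use Proposition 4(i) throughout.

Put $\mathsf m(z,\eta)=n^{-1}\sum_kG_{kk}(z)$. The law of $X^{\rm G}$ is invariant under conjugation by a Haar orthogonal or unitary matrix $O$. For a fixed matrix $F$, concentration of linear and quadratic forms on the sphere gives, w.o.p.,
$$(OFO^*)_{kl}-\delta_{kl}\,n^{-1}\operatorname{Tr}F\prec\|F\|_{\rm HS}/n.$$
Apply this to the four $n\times n$ corners of $G$, using $\|G\|_{\rm HS}^2=2N/\eta^2$. W.o.p., at all the points involved in the control variables,
$$\|G_{kl}-\delta_{kl}\mathsf m\|\prec(n\eta)^{-1}=n^{-a/2}.$$
Moreover $\|\Im\mathsf m\|=N/(n\eta)\prec n^{-a/2}$, and
$$\|\mathsf m\|\le\frac2n\sum_i(s_i^2+\eta^2)^{-1/2}\le C\sum_{k\ge0}\frac{N(z,2^k\eta)}{n2^k\eta}\le C\log n.$$

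The derivatives of $\mathsf m(z,\eta')$ in $z$ and $\eta'$ are at most $CN(z,\eta')/(n\eta'^2)$. Integrate them along the path
$$(z,\eta)\to(z,\eta_*)\to(\zeta,\eta_*)\to(\zeta,\eta).$$
Since $n\eta_*^2\ge\ell$, this gives
$$\|\mathsf m(z,\eta)-\mathsf m(\zeta,\eta)\|\prec(n\eta)^{-1}+r/\ell\le2\rho^2.$$
Hence all control variables are at most $n^{-\epsilon/2}$ in absolute value, w.o.p.

If $s(z)>s_*$, then $N(z,\eta)\le2(\eta/s_*)^2N(z,s_*)\prec n^{-a}$. By Proposition 4(ii), with probability at least $1-n^{-a/2}$ the remaining $z\in\mathcal D^+$ have total area at most $n^{-a/2}\ell^2=n^{-3a/10}r^2$. In that case $W_\zeta\prec n^{-3a/10}$ for all $\zeta\in\mathcal Z$.

Thus $S_0\le n^{-5}$ with probability at least $1-2n^{-a/2}$. ∎

### 4.3 Conclusion

Take
$$f_\zeta=\min\Big(n^\epsilon,\sup_{D(\zeta,r)}f\Big)+\tfrac12n^{-\epsilon}\,\mathbf 1\big\{\operatorname{dist}(\zeta,\{f>0\})\le\tfrac12n^{-\epsilon}\ell\big\}.$$
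We claim that if $S_0\le1$ and $\|X\|\le n$, then
$$\min(\mu_X(f),n^\epsilon)\le S_f\le\mu_X(g).\tag{8}$$
On this event, Lemma 6 and (5) hold for all $\zeta\in\mathcal Z$.

*Upper bound.* By (5),
$$S_f\le\sum_j\ \sum_{\zeta:\,\lambda_j\in B_\zeta}f_\zeta\big(\psi_\zeta(\lambda_j)+3\rho^{1/5}\big).$$
Each inner sum is at most $\max f_\zeta+Cn^\epsilon\rho^{1/5}$. If it is nonzero, the hypothesis on $g$ gives $g(\lambda_j)\ge\max f_\zeta+\frac12n^{-\epsilon}$. This proves the upper bound.

*Lower bound.* We may assume $S_f\le n^\epsilon$. Let $\mathcal Z'$ be the set of lattice points within distance $r$ of an eigenvalue in $\{f>0\}$. Fix $\zeta\in\mathcal Z'$. Every lattice point $\zeta'$ within distance $O(r)$ of $\zeta$ has $f_{\zeta'}\ge\frac12n^{-\epsilon}$, and hence $L_{\zeta'}\le3n^{2\epsilon}$.

Put $m_k=\mu_X(D(\zeta,4kr))\le n$. Summing Lemma 6 over nearby $\zeta'$ gives
$$m_k\le C_k\big(n^{2\epsilon}+\rho^{1/4}m_{k+1}\big).$$
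After boundedly many iterations we obtain $\mu_X(B_\zeta)\le Cn^{2\epsilon}$.

Now keep only the terms of $S_f$ with $\zeta\in\mathcal Z'$ and use (5). Each eigenvalue accounts for boundedly many points of $\mathcal Z'$, so
$$S_f\ge\sum_{j:\,f(\lambda_j)>0}\Big(\min(f(\lambda_j),n^\epsilon)+\tfrac12n^{-\epsilon}-Cn^{3\epsilon}\rho^{1/5}\Big).$$
This proves (8).

By Lemma 8 and Markov's inequality for $\|X\|_{\rm HS}^2$, (8) fails with probability $\prec\rho^{1/2}$. The same is true for $X'$. Lemmas 7 and 8 also give
$$\mathbb Ee^{-S_f(X)}-\mathbb Ee^{-S_f(X')}\prec\rho^{1/2}.$$
Therefore
$$\mathbb Ee^{-\mu_X(g)}\le\mathbb Ee^{-\mu_{X'}(f)}+e^{-n^\epsilon}+n^{C\epsilon}\rho^{1/2},$$
which proves Theorem 1, given Proposition 4. ∎

## 5. A flow lemma

We use random characteristics, as introduced for Wigner matrices in [SW]. Let $Y_t=Y_0+n^{-1/2}\mathbf B_t$, where $Y_0$ is any deterministic complex matrix and $\mathbf B$ has independent standard $\mathbb F$-Brownian entries. Starting from $\eta_0>0$, define
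$$\Pi_t=\eta_t^2(Y_t^*Y_t+\eta_t^2)^{-1},\qquad N_j(t)=\operatorname{Tr}\Pi_t^j,\qquad v_t=\frac{N_1(t)}{n\eta_t},\qquad\dot\eta_t=-v_t.$$

**Lemma 9.** Put $\hat\eta=\eta_0-Tv_0$ and $K=n\hat\eta v_0$, and suppose $K\ge n^{\epsilon/2}$. Then w.o.p. the flow exists on $[0,T]$, and each of the following holds w.o.p.

(a) $v_t=(1+o(1))v_0$ and $\eta_t=(1+o(1))(\eta_0-tv_0)$, uniformly on $[0,T]$.

(b) $N_3(T)\le C\big(N_3(0)+N_2(0)^2/K\big)$.

(c) For any given $t\le T$, $\|\Pi_T-\Pi_{T-t}\|\le n^\epsilon v_0\sqrt{nt}$.

*Proof.* Let $A=(YY^*+\eta^2)^{-1}$, $B=(Y^*Y+\eta^2)^{-1}$ and $R=BY^*$. Then $\operatorname{Tr}A=\operatorname{Tr}B$ and $RR^*=\eta^{-2}(\Pi-\Pi^2)$. The Wirtinger derivatives in $Y_{ij}$ are
$$\partial B=-RE_{ij}B,\quad\bar\partial B=-BE_{ji}R^*,\quad\partial R=-RE_{ij}R,\quad\bar\partial R=\eta^2BE_{ji}A.$$
Summing over $i,j$ gives $\sum\bar\partial\partial B=(\operatorname{Tr}B)(B-2\eta^2B^2)$ and $\sum\partial^2B=2RR^{\mathsf T}B$. Also $\partial_\eta\Pi=2(\Pi-\Pi^2)/\eta$. Itô's formula now yields
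$$d\Pi=-\frac v\eta\Pi\,dt-(R\,dY\,\Pi+{\rm h.c.})+\frac{\mathbf 1_{\mathbb F=\mathbb R}}n(RR^{\mathsf T}\Pi+{\rm h.c.})\,dt.\tag{9}$$

For $j\le3$ it follows that
$$dN_j=\frac j{n\eta^2}\Big[-N_1N_j+\sum_{k=0}^{j-2}N_{j-k}(N_{k+1}-N_{k+2})+O(N_j)\Big]dt-2j\operatorname{Re}\operatorname{Tr}(\Pi^jR\,dY).\tag{10}$$
The $O(N_j)$ term occurs only for $\mathbb F=\mathbb R$. It consists of traces $\eta^2\operatorname{Tr}[\Pi^kR(\Pi^{j-k}R)^{\mathsf T}]$ and their conjugates, which are bounded using Hölder's inequality and $\|R\|\le1/\eta$. The martingale in (10) has quadratic variation rate at most
$$\frac{CN_{2j+1}}{n\eta^2}\le\frac{C\min(N_j,N_j^2)}{n\eta^2}.$$

(a) Put $\hat\eta_t=\eta_0-tv_0$. Stop the process when $v_t/v_0$ or $\eta_t/\hat\eta_t$ leaves $(\frac12,\frac32)$. Before stopping,
$$\int_0^t\frac{ds}{n\eta_s^2}\le\frac C{nv_0\hat\eta_t}\le\frac CK.\tag{11}$$
In $dv$, the leading drift from (10) cancels against $\dot\eta$. What remains is a drift $O(v/(n\eta^2))$ and a martingale with quadratic variation rate $O(v/(n^2\eta^3))$. Up to time $t$, these integrate to $O((n\hat\eta_t)^{-1})$ and $O((n\hat\eta_t)^{-2})$ respectively.

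Apply the exponential martingale inequality on each dyadic range of $\hat\eta_t$. There are $O(\log n)$ such ranges, because $v_0\le1/\eta_0$ implies $\eta_0/\hat\eta\le n$. W.o.p., up to the stopping time,
$$|v_t-v_0|\le\frac{n^{\epsilon/4}}{n\hat\eta_t}=o(v_0),\qquad|\eta_t-\hat\eta_t|\le\frac{n^{\epsilon/4}\log n}{nv_0}=o(\hat\eta).$$
So the process is not stopped, and (a) holds.

(b) Apart from the $O(N_j)$ term, the bracket in (10) equals $-N_2^2$ for $j=2$ and $N_2^2-2N_2N_3$ for $j=3$. The remaining terms of (10) have the form $N_j\,dM_j$. By (11), $M_j$ has total drift and quadratic variation $O(1/K)$. Its stochastic exponential therefore stays in $[\frac12,2]$ w.o.p.

Variation of constants gives first $N_2(t)\le CN_2(0)$, and then
$$N_3(T)\le CN_3(0)+C\int_0^T\frac{N_2(t)^2}{n\eta_t^2}\,dt.$$
Together with (11), this proves (b).

(c) We may assume $nv_0^2t\le1$, since $0\le\Pi\le1$. On $[T-t,T]$, the drift in (9) has norm at most $Cv_0t/\hat\eta\le Cnv_0^2t$. The martingale has Hilbert–Schmidt quadratic variation rate at most
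$$Cn^{-1}\|R\|^2_{\rm HS}\|\Pi\|_{\rm HS}^2\le Cnv_0^2.$$
The Burkholder–Davis–Gundy inequality in Hilbert space, applied to the stopped process, proves (c). ∎

## 6. Proof of Proposition 4

Since $\|X^{\rm G}\|\le5$ w.o.p., only points $z=x+iy$ with $|z|\le10$ need attention. Put $\delta=1-\tau$. Realize $X^{\rm G}-z$ as $Y_T$, with $Y_0=\sqrt\tau H-z$ and $T=\delta$.

We use the rigidity theorem of [EYY]: w.o.p., $\|H\|\le2+n^{-2/3+\epsilon}$, and the eigenvalue counting function of $H$ differs from its semicircle approximation by at most $n^\epsilon$, uniformly on $\mathbb R$. Condition on such an $H$, with eigenvalues $h_j$.

### Step 1. Initial data

For $0\le\xi\le\xi_2:=1-10^{-4}$, put $q=1-\xi$. Let $\mathcal E_\xi$ be the closed elliptical region with semi-axes
$$\alpha=q^{-1/2}+\tau q^{1/2},\qquad\beta=q^{-1/2}-\tau q^{1/2}.$$
Then
$$\frac{d\alpha}{d\xi}=\frac\beta{2q},\qquad\frac{d\beta}{d\xi}=\frac\alpha{2q},\qquad\max(\delta,\xi)\le\beta\le C(\delta+\xi).$$
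The distance from $\partial\mathcal E_\xi$ to the focal segment $[-2\sqrt\tau,2\sqrt\tau]$ is $\alpha-2\sqrt\tau\asymp\beta^2$.

Put $\xi_1=n^{2\epsilon}(nd)^{-1/2}$. For $\xi\in[\xi_1,\xi_2]$ we have $\beta\ge d$ and
$$n\beta^3\ge n\xi\beta^2\ge J:=n\xi^2\beta\ge n^{4\epsilon}.\tag{12}$$
Define
$$\bar K(\xi)=n\xi\big(1-x^2/\alpha^2-y^2/\beta^2\big).$$
This function is continuous, is increasing where it is positive, and satisfies $\bar K(\xi_2)\ge n/2$. Let $\xi(z)$ be the least $\xi\ge\xi_1$ with $\bar K(\xi)\ge n^\epsilon$.

For $\xi\in[\xi(z),\xi_2]$, start the flow at $\eta_0=\beta\sqrt{\bar K/(n\xi)}$. The point $w=x+i\sqrt{y^2+\eta_0^2}$ lies on $\partial\mathcal E_\xi$. So $w=1/m+\tau m$ with $|m|^2=q$, where
$$m=\int(w-\sqrt\tau h)^{-1}\,d\rho_{\rm sc}(h).$$
In particular $|\operatorname{Im}m|/\operatorname{Im}w=\sqrt q/\beta$.

By (12), the function $h\mapsto|w-\sqrt\tau h|^{-2}$ has size and total variation $O(\beta^{-4})$ on $|h|\le2+n^{-2/3+\epsilon}$. Rigidity therefore gives
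$$\frac{v_0}{\eta_0}=\frac1n\sum_j|w-\sqrt\tau h_j|^{-2}=\frac{\sqrt q}\beta+O\Big(\frac{n^\epsilon}{n\beta^4}\Big).$$
Also $1-\delta\sqrt q/\beta=\xi/(\sqrt q\beta)$. By (12), the error term is negligible in both $v_0$ and $\hat\eta=\eta_0-\delta v_0$. We conclude that
$$v_0\asymp\frac{\eta_0}\beta\le1,\quad\hat\eta\asymp\sqrt{\frac{\bar K\xi}n},\quad K\asymp\bar K,\quad N_1(0)\asymp\frac{\bar K\beta}\xi,\quad\|\Pi_0\|\le\frac{C\bar K}{n\xi\beta^2}.\tag{13}$$
Thus Lemma 9 applies, and $\hat\eta\ge n^\epsilon\eta_*$.

### Step 2. Proof of (i)

We have $\beta(\xi_1)\le Cn^{2\epsilon}d$, and hence $\alpha(\xi_1)-(1+\tau)\le Cn^{4\epsilon}\ell$. In all three cases, every $z\in\mathcal D^+$ therefore satisfies
$$1-x^2/\alpha^2-y^2/\beta^2\le Cn^{4\epsilon}\ell\qquad\text{at }\xi=\xi_1.$$
In cases (B) and (C) this uses $\beta\asymp1$. It follows that $\bar K(\xi(z))\le Cn^{6\epsilon}$.

With $\xi=\xi(z)$, Lemma 9(a) gives $N(z,\eta_*)\le N(z,\eta_T)\le Cn^{6\epsilon}$. For larger $\xi$ it gives $N(z,\eta_T)=n\eta_Tv_T\le Cn\eta_T$. As $\xi$ increases to $\xi_2$, the quantity $\sqrt{\bar K\xi/n}\asymp\eta_T$ increases continuously to order one.

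The function $N(z,\cdot)$ is increasing, so $O(\log n)$ values of $\xi$ give (i) for a fixed $z$. Singular values are 1-Lipschitz in $z$, so a net of polynomial size makes the bound uniform. This proves (i).

From now on we take $\xi=\xi(z)$.

### Step 3. Points outside the ellipse

Let $\xi'\ge\xi_1$, and suppose $z$ is not in the interior of $\mathcal E_{\xi'}$. Then $\xi>\xi'$ and $\bar K=n^\epsilon$. By (12) and (13),
$$N_2(0)\le C\bar K^2/J,\qquad N_3(0)\le C\bar K^3/J^2.$$
Lemma 9(b) gives $\|\Pi_T\|^3\le C\bar K^3/J^2=o(1)$. Since $\|\Pi_T\|=\eta_T^2/(s(z)^2+\eta_T^2)$, we obtain w.o.p.
$$s(z)\ge c\sqrt{\xi/n}\,J^{1/3}\ge c\,(\xi')^{7/6}n^{-1/6}d^{1/3}.\tag{14}$$
For $\xi'=\xi_1$, the right side exceeds $\eta_*\geq s_*$.

To prove (ii), it therefore suffices to show that
$$\ell^{-2}\int_{\mathcal N}\mathbb P(s(z)\le s_*)\,d^2z\prec n^{-2a},\qquad\mathcal N=\mathcal D^+\cap\mathcal E_{\xi_1}.\tag{15}$$
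In case (A), the points of $\mathcal N$ satisfy
$$x-1-\tau\prec\ell,\qquad y\prec d\sqrt\ell=n^{1/4}d^{3/4}\ell.\tag{16}$$

### Step 4. The range $\delta\le n^{-1/2}$

This occurs only in case (A), and then $\ell=\eta_*=n^{-2/3}$. For $z\in\mathcal E_{\xi_1}$, the derivative formulas for $\alpha$ and $\beta$ give $\bar K(2\xi_1)\ge cn\xi_1^2\beta(\xi_1)\ge n^\epsilon$. So $\xi\le2\xi_1$, which implies $\eta_0\prec\ell$ and $v_0\prec n^{-1/3}$.

Apply Lemma 9(c) with $t=T$. W.o.p., if $s(z)\le s_*$, then
$$1-\|\Pi_0\|\le s_*^2/\eta_T^2+\|\Pi_T-\Pi_0\|\prec n^{-1/12}.$$
This means that $\operatorname{dist}(z,\operatorname{spec}\sqrt\tau H)^2\prec n^{-1/12}\ell^2$.

By (16) and rigidity, the number of eigenvalues of $\sqrt\tau H$ within distance $\ell$ of $\mathcal N$ is $\prec1$. So the left side of (15) is $\prec n^{-1/12}$.

### Step 5. A small-ball estimate for $\delta>n^{-1/2}$

Take $t=n^{-1/2-16\epsilon}\le T$. Then $Y_T=Y_{T-t}+\omega Z'$, where $\omega=n^{-3/4-8\epsilon}$ and $Z'$ is a standard Gaussian matrix independent of the past. Since $v_0\le Cn^{-1/4+6\epsilon}$, Lemma 9 gives, w.o.p.,
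$$\|\Pi_T-\Pi_{T-t}\|=o(1),\qquad N_1(T-t)\prec1.$$

Let $V$ be the spectral subspace of $\Pi_{T-t}$ for the interval $[\frac12,1]$. In the real case, replace $V$ by $V+\bar V$. Choose an orthonormal basis $b_1,\dots,b_k\in\mathbb F^n$ of $V$, measurable with respect to the past. We have $k\le4N_1(T-t)\prec1$.

Suppose $s(z)\le s_*$, and let $w$ be a corresponding unit right singular vector. Then $w^*\Pi_{T-t}w=1-o(1)$. Hence $|b_j^*w|\ge(2k)^{-1/2}$ for some $j$.

We now use a column-distance argument, as in [SST]. Let $\nu_j$ be a unit vector orthogonal to $Y_T(b_j^\perp)$, chosen as a function of $Y_T|_{b_j^\perp}$. Then $\nu_j^*Y_T=(\nu_j^*Y_Tb_j)b_j^*$. Applying this identity to $w$ gives
$$\|Y_T^*\nu_j\|=|\nu_j^*Y_Tb_j|\le\sqrt{2k}\,s_*.\tag{17}$$

Condition on the past and on $Z'|_{b_j^\perp}$. Then $\nu_j^*Y_Tb_j$ is a constant plus the Gaussian variable $\omega\nu_j^*Z'b_j$.

If $\mathbb F=\mathbb C$, this Gaussian is circular. If $\mathbb F=\mathbb R$, its principal standard deviations are $\omega\sqrt{1-\vartheta^2}$ and $\omega\vartheta$, where
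$$\vartheta=\vartheta(\nu_j)=\min_\phi\|\operatorname{Im}(e^{i\phi}\nu_j)\|\le2^{-1/2}.$$
A related use of non-real shifts appears in [BGKS].

Summing over $j$, we obtain
$$\mathbb P(s(z)\le s_*)\prec\begin{cases}n^{-1/2+2a},&\mathbb F=\mathbb C,\\ \min\big(n^{-1/4+a},\ n^{-1/2+2a}/\vartheta_0\big),&\mathbb F=\mathbb R.\end{cases}\tag{18}$$
Here $\vartheta_0\geq 0$ is any deterministic number such that, w.o.p., every unit vector $\nu$ with $\|Y_T^*\nu\|\le n^{a}s_*$ has $\vartheta(\nu)\ge\vartheta_0$.

In case (B), $\operatorname{area}\mathcal N\prec\ell^2$. In case (A), $\operatorname{area}\mathcal N\prec n^{1/4}\ell^2$. So (18) proves (15) in case (B) and in the complex case (A).

### Step 6. The real case (A)

By (16) and the first real bound in (18), the points with $|y|\le n^{1/4-3a}\ell$ contribute $\prec n^{-2a}$ to (15).

Suppose $\mathcal N$ contains other points. Then (16) forces $d\ge n^{-5a}$, and these points satisfy
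$$n^{-1/4-6a}\le|y|\prec n^{-1/4}.$$
Let $z_0=\alpha(n^{-1/4})$, the right vertex of $\mathcal E_{n^{-1/4}}$. Then $|z-z_0|\prec n^{-1/4}$. By (14), w.o.p. the real matrix $\mathcal R=((X^{\rm G})^{\mathsf T}-z_0)^{-1}$ has norm at most $1/s_0$, where $s_0=n^{-11/24-2a}$.

Let $\nu$ be a unit vector for which $e=Y_T^*\nu$ has norm at most $n^as_*$. Choose its phase so that $\|\operatorname{Im}\nu\|=\vartheta(\nu)$. We have
$$\frac\nu{\bar z-z_0}=\mathcal R\nu+\frac{\mathcal Re}{\bar z-z_0}.$$
Take imaginary parts and use $|z-z_0|\ge|y|\ge s_0$. This gives
$$\frac{|y|}{\sqrt2\,|z-z_0|^2}\le\frac{2\vartheta(\nu)}{s_0}+\frac{\|e\|}{s_0|y|}.$$
Since $\|e\|/|y|\le n^{-1/2}$, we may take $\vartheta_0=n^{-5/24-8a-C\epsilon}$.

By the second real bound in (18), these points contribute
$$\prec n^{1/4}\cdot n^{-1/2+2a}\cdot n^{5/24+8a}=n^{-1/24+10a}\le n^{-2a}.$$

### Step 7. Case (C)

Here $\mathcal N$ is an annulus of width $\prec\ell=n^{-1/2}$. Its part with $|y|\le n^{-1/3}$ has area $\prec n^{1/6}\ell^2$. By (18), that part contributes $\prec n^{-1/12+a}$ to (15). The rest has area $\prec n^{1/2}\ell^2$, and contributes $\prec n^{-1/4}$ by Lemma 10 below. This completes the proof of Proposition 4. ∎

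## 7. A Ginibre estimate outside the unit disc

For complex Ginibre matrices, a bound of the following type is proved in [CESX2]. We treat both fields by a change of variables in the spirit of [Ed].

**Lemma 10.** Let $X$ be a real or complex Ginibre matrix. Suppose $z=x+iy$ satisfies $|y|\ge n^{-1/3}$ and
$$\sqrt{0.6\log n/n}\le|z|^2-1\le n^{-1/3}.$$
Then $\mathbb P(s(z)\le s_*)\le n^{-3/4}$ for large $n$.

*Proof.* Put $Y=X-z$ and $w=Y^{-1}\mathbf g$. Here $\mathbf g\in\mathbb C^n$ is independent of $X$ and has density
$$\varphi(\mathbf g)=(\iota n/\pi)^ne^{-\iota n\|\mathbf g\|^2},$$
with $\iota$ as in Corollary 3. If $s(z)\le s_*$, then with conditional probability at least $1/e$,
$$\|w\|^2\ge2t_0,\qquad t_0:=\tfrac12n^{1-2a}.$$
So it suffices to bound the probability of this event. The density of $w$ is $\mathbb E[|\det Y|^2\varphi(Yw)]$.

We first record a determinant bound. Let $\Xi$ have independent centred entries, with variance $u_j/n$ in column $j$. Orthogonality of distinct multilinear monomials gives
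$$\mathbb E|\det(M+\Xi)|^2=\sum_{|I|=|J|}|J|!\prod_{j\in J}\frac{u_j}n\;|\det M_{I^c,J^c}|^2.$$
Suppose $M=M_0\oplus(-zI)$, where $M_0$ has size $k\le2$, and that $u_j=1$ for $j>k$. Let $c_m$ be the sum of $\prod_{j\in J}u_j\,|\det(M_0)_{I^c,J^c}|^2$ over $I,J\subset\{1,\dots,k\}$ of size $m$. Since $\binom nl\,l!/n^l\le e^{-l(l-1)/2n}$ and $|z|\ge1$,
$$\mathbb E|\det(M+\Xi)|^2\le C|z|^{2n}\big(n^{1/2}c_0+c_1+c_2\big).\tag{19}$$

Put $\phi(t)=t-1-\log t$. If $\theta=1-O(1/t_0)$, the hypothesis on $z$ gives
$$e^{-n\phi(\theta|z|^2)}\le n^{-0.29}.\tag{20}$$

*Complex case.* By invariance, take $w=\sqrt t\,e_1$. Put $u=1/(1+t)$ and $\theta=1-u$. Then
$$\mathbb E\varphi(Yw)=(nu/\pi)^ne^{-n\theta|z|^2}.$$
Under the law tilted by $\varphi(Yw)$, the first column of $X$ has mean $\theta ze_1$ and entry variance $u/n$. So (19) applies with $c_0=u^2|z|^2$, $c_1=u$ and $c_2=0$.

The volume element is $\pi^nt^{n-1}dt/(n-1)!$. By Stirling's formula, for $t\ge t_0$ the density of $\|w\|^2$ is at most $Cn^{1/2}t^{-2}e^{-n\phi(\theta|z|^2)}$. By (20), its integral over $t\geq t_0$ is at most $Cn^{0.21}/t_0=o(n^{-3/4})$.

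*Real case.* Let $t_1\ge t_2$ be the eigenvalues of the Gram matrix of $(\operatorname{Re}w,\operatorname{Im}w)$. We must bound $\mathbb P(t_1\ge t_0)$. By phase and orthogonal invariance, take $w=\sqrt{t_1}\,e_1+i\sqrt{t_2}\,e_2$. The Wishart volume element is
$$\frac{(2\pi)^n}{4(n-2)!}(t_1t_2)^{(n-3)/2}(t_1-t_2)\,dt_1dt_2.$$
We have $\|Yw\|^2=\sum_jt_j\|Xe_j-A_j\|^2$, where $A_1,A_2$ are the columns, padded with zeros, of
$$A=\begin{pmatrix}x&y\sqrt{t_1/t_2}\\-y\sqrt{t_2/t_1}&x\end{pmatrix}.$$
Put $u_j=1/(1+t_j)$, $\theta_j=1-u_j$, $\theta=\sqrt{\theta_1\theta_2}$ and $\Gamma=\sqrt{t_1u_2}-\sqrt{t_2u_1}$. Then
$$\mathbb E\varphi(Yw)=\Big(\frac n{2\pi}\Big)^n\prod_ju_j^{n/2}e^{-n\theta_j\|A_j\|^2/2},\qquad\sum_j\theta_j\|A_j\|^2\ge2\theta|z|^2+y^2\Gamma^2.$$

Under the tilted law the entries remain independent. Column $j\le2$ has mean $\theta_jA_j$ and entry variance $u_j/n$. So (19) applies with $M_0=A\operatorname{diag}(\theta_1,\theta_2)-z$ and
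$$c_0=|z|^2\,\big|xu_1u_2+iy(1-\theta^2)\big|^2,\quad c_1=u_1\|M_0e_2\|^2+u_2\|M_0e_1\|^2,\quad c_2=u_1u_2.$$
The density of $(t_1,t_2)$ is therefore at most
$$Cn^{3/2}\frac{t_1-t_2}{(t_1t_2)^{3/2}}\,e^{-n\phi(\theta|z|^2)-ny^2\Gamma^2/2}\,\big(n^{1/2}c_0+c_1+c_2\big).\tag{21}$$
We split the region $t_1\ge t_0$ into two parts.

If $t_2\le t_1/2$, then
$$\Gamma^2\ge ct_1u_2\ge c,\qquad c_0+c_1+c_2\le Cu_2,\qquad e^{-n\phi(\theta|z|^2)}\le C\theta_2^{3/2}.$$
Since $ny^2\ge n^{1/3}$, (21) is at most
$$Cn^2t_1^{-3}(t_1u_2)^{5/2}e^{-cn^{1/3}t_1u_2}\le t_1^{-3}e^{-c'n^{1/3}}.$$
The integral of this bound is negligible.

If $t_2>t_1/2$, then
$$\Gamma\ge c(t_1-t_2)/t_1,\qquad\|M_0\|\le C|y|,\qquad n^{1/2}c_0+c_1+c_2\le Cy^2/t_1.$$
Also (20) applies. Integrating (21) first in $t_2$ gives at most
$$Cn^{3/2-0.29}\int_{t_0}^\infty t^{-3}\cdot\frac{t^2}{ny^2}\cdot\frac{y^2}t\,dt=\frac{Cn^{0.21}}{t_0}=o(n^{-3/4}).\qquad∎$$
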